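\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

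\title[Uniqueness of the low temperature phase]{Uniqueness of the low temperature phase and the limit law of the atoms for directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider directed polymers on $\Z^d$, $d\ge1$, in an i.i.d.\ environment whose weights are convex functions of Gaussian variables, for instance Gaussian or exponential weights. We show that distinct low temperature states never coexist. Every local observable satisfies a law of large numbers along the polymer, and the free energy is continuously differentiable in the temperature, so that there is no first order transition. The endpoint distribution, taken up to translations, has a unique limit law in Ces\`aro mean, and the mass of its $\epsilon$-atoms has a deterministic Ces\`aro limit. We also construct the polymer measure of infinite length.

\bigskip
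\noindent\textit{MSC:} 60K37; 82B44.

\smallskip
\noindent\textit{Keywords:} Directed polymers in random environment, localization, free energy.
\end{abstract}

\maketitle

\section{Introduction}

The directed polymer is a random walk reweighted by a random space-time potential. It goes back to Huse and Henley \cite{HH}, and its rigorous study to \cite{IS,Bo}; see \cite{Co} for a general account. One speaks of low temperature when the quenched free energy $p(\beta)$ is smaller than the annealed one $\lambda(\beta)$. This covers all $\beta>0$ in dimensions $1$ and $2$ \cite{CV,La}, and it is now known to coincide with strong disorder \cite{JL}.

At low temperature the endpoint of the polymer has atoms of macroscopic mass \cite{CH,CSY}. Vargas \cite{Va} introduced the $\epsilon$-atoms and showed that they carry all the mass when $\lambda(\beta)=\infty$. Bates and Chatterjee \cite{BC} proved the same throughout the low temperature phase. They did so by showing that all limit points of the empirical measure of the endpoint distributions solve a variational problem.

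These theorems describe every limit point, but they do not say that there is only one. Two different states could have the same free energy. The mass of the atoms might then have no limit, and $p$ might have a corner. Convexity excludes corners only outside a countable set of temperatures, and differentiability of $p$ appears as a hypothesis in results on path localization \cite{BC2}. Limit laws for the endpoint have been found in exactly solvable models in dimension $1$ \cite{CN,DZ}. Polymers of infinite length have been constructed in weak disorder \cite{CY} and, using the ordering of paths, in dimension $1$ \cite{BL,JR}. The recent works \cite{OA,JRS} concern regularity in the direction for planar models at zero temperature.

In this article, we prove that the low temperature state is unique, in every dimension, for weights which are convex functions of a Gaussian variable. We do this in the bulk of the polymer (theorem \ref{th:bulk}), at its endpoint (theorem \ref{th:end}) and at its starting point (theorem \ref{th:start}).

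The main estimate is proposition \ref{prop:rich}. It gives a sequence of space-time boxes such that, with probability bounded below, the gain available inside the box is any prescribed multiple of the cost of reaching it. Such a box attracts polymers with different boundary conditions and forces them to meet. Its existence is proved by contradiction. If there were no such boxes, a renormalization would show that the mean point-to-point loss at length $n$ grows more slowly than any power of $n$. An entropy argument shows that this is false at low temperature.

Several ideas come from earlier work. The renormalization is related to Alexander's approximation of subadditive functions \cite{Al} and uses Kesten's counting of skeletons \cite{Ke}. The use of Ehrhard's inequality to compare the two tails of a convex function is due to Paouris and Valettas \cite{PV}. Rare gains located along the polymer are central in \cite{JL}. Random and nonrandom fluctuations were compared up to constants in \cite{BSS}, for rotationally invariant planar models. Forcing a path by a correlation inequality is a common device in passage percolation, and coupling on successive scales goes back to \cite{Ke2}.

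Section 2 contains the definitions and section 3 the results. The main estimate is proved in section 4, and the theorems are deduced from it in section 5.

\section{The model and definition of the observables}

\subsection{The model}
Let $(\omega,P)$ be the simple random walk on $\Z^d$ started at $0$. Under $Q$, let $(\eta(t,x))_{(t,x)\in\Z\times\Z^d}$ be i.i.d. We write $Q[\cdot]$ for the expectation and set
\[
\lambda(\beta)=\ln Q[e^{\beta\eta(0,0)}],\qquad \bar\beta=\sup\{\beta:\lambda(\beta)<\infty\}.
\]

\noindent\textbf{Assumptions.} We have $\eta(t,x)=\psi(\xi(t,x))$, where the $\xi(t,x)$ are independent standard Gaussian variables and $\psi:\R\to\R$ is convex and not constant. Moreover $0<\beta<\bar\beta$.

\smallskip
The choice $\psi(x)=x$ gives the Gaussian environment, with $\bar\beta=\infty$. The choice $\psi(x)=-\ln Q(\xi>x)$ gives the exponential one. In all cases the weights are unbounded above, and their negative part has all exponential moments.

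The polymer measure and the free energy are
\[
\mu_n(d\omega)=\frac{e^{\beta H_n(\omega)}}{Z_n}P(d\omega),\quad H_n(\omega)=\sum_{t=1}^n\eta(t,\omega_t),\quad p(\beta)=\sup_n\frac{Q[\ln Z_n]}n .
\]
By \cite{Va}, $n^{-1}\ln Z_n\to p(\beta)$ almost surely and in $L^1$, and $p\le\lambda$. As in \cite{Va}, we use Martin's bound on greedy lattice animals \cite{Ma}, which gives
\begin{equation}\label{eq:animal}
\lim_{K\to\infty}\limsup_{n\to\infty}\frac1nQ\Big[\max_\omega\sum_{t\le n}(|\eta(t,\omega_t)|-K)_+\Big]=0 .
\end{equation}

\subsection{Local observables and endpoint distributions}
A \emph{local observable} of range $r$ is a bounded measurable function $\phi$ of the environment and the path near a point of the path:
\[
\phi_t=\phi\big((\eta(t+s,\omega_t+y))_{|s|,|y|\le r},\ (\omega_{t+s}-\omega_t)_{|s|\le r}\big).
\]
We set $\Phi_{(s,t]}=\sum_{s+r<j\le t-r}\phi_j$. This sum involves only times in $(s,t]$.

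The endpoint distribution is $f_n=\mu_n(\omega_n=\cdot)$. We view it in the space $\cP$ of probability measures on $\Z^d$ modulo translations, with the distance $\inf_y\|f-f'(\cdot+y)\|_{TV}$. This space is complete and separable. Following \cite{Va}, the set of $\epsilon$-atoms at time $j$ is
\[
\mathcal A_j^\epsilon=\{x:\mu_{j-1}(\omega_j=x)>\epsilon\}.
\]

\section{Results}

\subsection{Absence of first order transitions}
\begin{theorem}\label{th:bulk}
Suppose that $p(\beta)<\lambda(\beta)$. For each local observable $\phi$ there is a deterministic number $m_\beta(\phi)$ such that, for all $\epsilon>0$,
\[
\limsup_{n\to\infty}\frac1n\ln\mu_n\big(|n^{-1}\Phi_{(0,n]}-m_\beta(\phi)|>\epsilon\big)<0\qquad Q\text{-a.s.}
\]
\end{theorem}

\begin{corollary}\label{cor:C1}
In every dimension, $p$ is continuously differentiable on $(0,\bar\beta)$.
\end{corollary}

In particular the energy $H_n/n$ concentrates at $p'(\beta)$. In the Gaussian case, integration by parts then shows that the mean overlap $\frac1n\sum_{t\le n}Q[\mu_n^{\otimes2}(\omega_t=\omega'_t)]$ converges to $1-p'(\beta)/\beta$ for every $\beta>0$.

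\subsection{The limit law of the atoms}
\begin{theorem}\label{th:end}
Suppose that $p(\beta)<\lambda(\beta)$. There is a probability measure $\nu_\beta$ on $\cP$ such that
\[
\frac1N\sum_{n=1}^N\delta_{f_n}\underset{N\to\infty}{\longrightarrow}\nu_\beta\quad\text{weakly},\qquad Q\text{-a.s.}
\]
Moreover, the law of $f_n$ converges to $\nu_\beta$ along a set of integers of density one.
\end{theorem}

Since the limit lives on $\cP$, no mass is lost and the atoms stay at bounded distance from each other. Let $f$ have law $\nu_\beta$, and let $\tilde f$ be its convolution with one step of the walk. The total mass of the atoms larger than $\epsilon$ is continuous at every measure with no atom equal to $\epsilon$. This gives the limit of the quantity bounded in \cite{Va,BC}.

\begin{corollary}
Suppose that $p(\beta)<\lambda(\beta)$. For all but countably many $\epsilon>0$,
\[
\lim_{n\to\infty}\frac1n\sum_{j=1}^n\mu_{j-1}(\omega_j\in\mathcal A_j^\epsilon)=\int\sum_x\tilde f(x)1_{\tilde f(x)>\epsilon}\,\nu_\beta(df)\qquad Q\text{-a.s.}
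\]
\end{corollary}

\subsection{The polymer of infinite length}
\begin{theorem}\label{th:start}
Suppose that $p(\beta)<\lambda(\beta)$. There is a Markov measure $\mu_\infty$ on infinite paths, depending measurably on $\eta$, such that for every $k$,
\[
\frac1N\sum_{n=1}^NQ\big[\|\mu_n(\omega_{\le k}\in\cdot)-\mu_\infty(\omega_{\le k}\in\cdot)\|_{TV}\big]\underset{N\to\infty}{\longrightarrow}0 .
\]
\end{theorem}

\begin{rem}
We do not remove the exceptional times, of density zero, in theorems \ref{th:end} and \ref{th:start}. The proofs give convergence along all integers if $Q[\ln Z_{n+1}-\ln Z_n]\to p(\beta)$, which we leave open. The convexity of $\psi$ is essential in section \ref{sec:cells}, and we do not treat general weights.
\end{rem}

\section{Large gains on a sequence of scales}

From now on $\beta$ is fixed, $p=p(\beta)<\lambda(\beta)$, and constants may depend on $d,\beta,\psi$.

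\subsection{Notation and a first lemma}
A nearest neighbour path $\pi$ from time $s$ to time $t$ has weight
\[
w(\pi)=\prod_{s<j\le t}\frac1{2d}\,e^{\beta\eta(j,\pi_j)-p}.
\]
Let $T_{s,t}(x,y)$ be the total weight of the paths from $z=(s,x)$ to $z'=(t,y)$, and let $G(z,z')=\ln T_{s,t}(x,y)$. The function $G$ is superadditive. It is increasing in $\eta$ and convex in $\xi$. Set $G_n=\ln Z_n-np$. Then $Q[G_n]\le0$, and so $Q[G(z,z')]\le0$.

We identify an even integer $L$ with the point $(L,0)$, and define
\[
D(L)=Q[G(0,L)_-].
\]
This function is subadditive.

Let $f,g\ge0$ be functions on $\Z^d$, with $f$ finitely supported. The \emph{$(f,g)$-polymer} on $[s,t]$ gives to $\pi$ the probability $f(\pi_s)w(\pi)g(\pi_t)/\langle f,T_{s,t}g\rangle$. If $T=T_{0,L}$ and $m=fg/\langle f,g\rangle$, then
\begin{equation}\label{eq:insert}
\frac{\langle f,Tg\rangle}{\langle f,g\rangle}\ge\sum_xm(x)T(x,x),\qquad\text{hence}\qquad Q\Big[\ln^-\frac{\langle f,Tg\rangle}{\langle f,g\rangle}\Big]\le D(L)
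\end{equation}
by Jensen's inequality. The next lemma is the argument of \cite{Va}, applied to a slab inserted at an intermediate time.

\begin{lemma}\label{lem:seed}
There is $\epsilon_0>0$ such that, for infinitely many even $n$ and all $t\le n$,
\[
Q\big(\max_x\mu_n(\omega_t=x)>\epsilon_0\big)\ge\epsilon_0 .
\]
\end{lemma}

\begin{proof}
Since $p<\lambda(\beta)$, we can fix an even $L$ with $Q[T(0,0)]\ge e^2$. The variables $T(x,x)$ have a finite range of dependence. By truncation and Chebyshev's inequality, $\sum_xm(x)T(x,x)\to Q[T(0,0)]$ in probability as $\max m\to0$. The negative part of its logarithm is bounded in $L^2$, by Jensen's inequality. So the logarithm has mean at least $1$ when $\max m\le\epsilon_0$, if $\epsilon_0$ is small.

There are infinitely many even $n$ with $Q[G_{n+L}-G_n]\le1/2$. Take $f=T_{0,t}(0,\cdot)$, $g=T_{t,n}1$ and an independent copy of $T$. Then $m=\mu_n(\omega_t=\cdot)$ and $\ln\langle f,g\rangle=G_n$, while $\ln\langle f,Tg\rangle$ has the law of $G_{n+L}$. Thus \eqref{eq:insert} gives $1/2\ge1-(1+D(L))Q(\max m>\epsilon_0)$. It remains to decrease $\epsilon_0$.
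\end{proof}

\subsection{A polynomial lower bound}
\begin{proposition}\label{prop:poly}
There is $c>0$ such that $D(n)\ge n^c$ for infinitely many even $n$.
\end{proposition}

We will raise polynomially many weights along the polymer at a bounded cost in entropy. The set of raised weights is built scale by scale. Placing it at a random position lowers its cost, and we sometimes double it when the cost is low.

We write $\Inf$ for mutual information. For a subprobability $\nu$ and a probability $\nu'$, let $\Ent(\nu|\nu')=\int\ln\frac{d\nu}{d\nu'}d\nu$, and define $\Ent^+$ with $\ln^+$ instead. Both are convex and decrease when images of the measures are taken. Moreover $\Ent\le\Ent^+\le\Ent+1/e$, and $\Ent^+$ increases with $\nu$. When $\nu$ is split into two parts, $\Ent^+$ exceeds the sum of their contributions by at most $\ln2$. If $\nu$ is a probability, then
\begin{equation}\label{eq:ent}
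\nu(E)\le\frac{\Ent(\nu|\nu')+1}{\ln(1/\nu'(E))}.
\end{equation}

\begin{proof}
Let $n$ be large and as in lemma \ref{lem:seed}. Under $\PP$, the environment has law $Q$, the path $\omega$ has conditional law $\mu_n$, and $\zeta_1,\dots,\zeta_n$ are independent copies of a weight. Let $\eta_t=\eta(t,\cdot)$ and $\cF_{s,t}=\sigma(\omega_{\le s},\eta_{\le t})$, where only positive times are included. We write $\mu^\eta(\omega_{\le a})$ for the probability that the polymer in the environment $\eta$ agrees with $\omega$ up to time $a$, and similarly for other sets of times.

\step{Step 1: raising weights.}
For $A\subset(0,n]$, let $\eta^A$ be obtained by replacing $\eta(t,\omega_t)$ by $\eta(t,\omega_t)\vee\zeta_t$ for $t\in A$. This increases $\mu^\eta(\omega)$, and the maximum of two weights has density at most $2$ with respect to one weight. Hence the law of $(\omega,\eta^A)$ is at most $2^{|A|}$ times that of $(\omega,\eta)$.

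Expand the product of the factors $1+(e^{\beta u_t}-1)1_{\pi_t=\omega_t}$, where $u_t$ is the increase at time $t$. This shows that $\mu^{\eta^A}$ is a mixture of the measures $\mu^\eta(\cdot\,|\,\pi_t=\omega_t,\ t\in A')$ with $A'\subset A$. If $A\subset(a,n]$, the Markov property gives
\[
\frac{\mu^\eta(\omega_{\le a})}{\mu^{\eta^A}(\omega_{\le a})}\le\max_{a<t\le n+1}\frac{\mu^\eta(\omega_{\le a})}{\mu^\eta(\omega_{\le a}|\omega_{[t,n]})}=\max_{a<t\le n+1}\frac{\mu^\eta(\omega_{[t,n]})}{\mu^\eta(\omega_{[t,n]}|\omega_{\le a})}.
\]
Given $\eta$ and $\omega_{\le a}$, the last likelihood ratio is a supermartingale as $t$ decreases, and it starts at $1$. By the maximal inequality,
\begin{equation}\label{eq:max}
\EE\Big[\max_{A\subset(a,n]}\ln^+\frac{\mu^\eta(\omega_{\le a})}{\mu^{\eta^A}(\omega_{\le a})}\Big]\le1 .
\end{equation}

Call $t$ \emph{good} if $\mu^\eta(\omega_t)>\epsilon_0$ and $\zeta_t\ge\eta(t,\omega_t)+1$. The first condition has probability at least $\epsilon_0^2$. By \eqref{eq:animal}, and since the weights are unbounded, $\frac1n\sum_t\PP(t\text{ is good})\ge c_0$ for a constant $c_0>0$. Jensen's inequality gives
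\begin{equation}\label{eq:gain}
G_n(\eta^A)\ge G_n(\eta)+\beta\epsilon_0\,\#\{t\in A:t\text{ is good}\}.
\end{equation}

\step{Step 2: the past of the path says little about the future environment.}
Given $\omega_t$ and $\eta_{\le t}$, the path before $t$ is independent of $\eta_{>t}$. Therefore $\Inf(\omega_{\le t};\eta_{>t}|\eta_{\le t})\le d\ln(2n+1)$. For $1\le i<j\le n$ put $\iota(i,j)=\Inf(\omega_i;\eta_j|\cF_{i-1,j-1})$. By the chain rule, for $a\le b\le s$,
\begin{equation}\label{eq:chain}
\Inf(\omega_{(a,b]};\eta_{(s,t]}|\cF_{a,s})=\sum_{a<i\le b}\ \sum_{s<j\le t}\iota(i,j).
\end{equation}
Summing the previous bound over $t$, we get $\sum_{i<j}(j-i)\iota(i,j)\le dn\ln(2n+1)$.

Let $K$ be a large multiple of $4$, and let $K^R\le\sqrt n<K^{R+1}$. A \emph{block} of level $r$ is an interval $W=(s,s+\ell]$ with $\ell=K^r$ and $s\in\ell\Z$. It has $K$ children, of length $l=\ell/K$. We use the blocks of level $R$ contained in $(0,n]$, and their descendants. Let $\cN(W)$ be the sum of the $\iota(i,j)$ such that $j-i\ge l$ and at least one of $i,j$ lies in $(s-\ell,s+2\ell]$.

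A bar with an index $r$ denotes the average over the blocks of level $r$. There are at least $n/2\ell$ such blocks, and a pair $(i,j)$ counts for at most six of them. Hence
\begin{equation}\label{eq:noise}
\sum_{r=1}^R\bar\cN_r\le24Kd\ln(2n+1)\le C_1R,\qquad C_1=C_1(K).
\end{equation}

\step{Step 3: the construction.}
Fix $M>K$ and $\varepsilon\in(0,1)$. Match the children of each block in pairs $I,I'$ whose left ends are at distance $2l$. To each block $W$ of positive level attach, independently, a uniform child $I_W$ and a Bernoulli variable $\chi_W$ of mean $\varepsilon$. For $W=(s,s+\ell]$, let $\QQ_W$ be the law under which $(\omega_{\le s-\ell},\eta_{\le s})$ is as under $\PP$, while $\eta_{>s}$ is independent of it and has law $Q$.

We define by induction a random set $A_W\subset W$ and an event $\cC_W$, on which $W$ is called \emph{cheap}. We write $\eta^W$ for $\eta^{A_W}$. At level $0$, $A_W=W$ and $\cC_W=\emptyset$. At a positive level, let $\rho_I$ be, for each child $I$, the density of the law of $(\omega_{\le s-\ell},\eta^I_{\le s+2\ell})$ with respect to $\QQ_W$. With $I=I_W$, set
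\[
\cC_W=\{\chi_W=0,\ \rho_I(\omega_{\le s-\ell},\eta^I_{\le s+2\ell})\le M^2\},\qquad \cD_W=\{\chi_W=1\}\cap\cC_I\cap\cC_{I'} .
\]
Let $A_W=A_I\cup A_{I'}$ on $\cD_W$, and $A_W=A_I$ otherwise.

By induction, $A_W$, $\cC_W$ and $\eta^W_{\le s+2\ell}$ are determined by $\cF_{s+\ell,s+2\ell}$ and by the auxiliary variables of $W$. By these we mean the $\zeta_t$ with $t\in W$ and the variables attached to $W$ and its descendants. The definition of $\cC_W$ gives
\begin{equation}\label{eq:cheap}
\PP\big(\cC_W,\ \eta^W_{(s,s+2\ell]}\in\cdot\ \big|\ \cF_{s-\ell,s}\big)\le M^2Q(\cdot).
\end{equation}
The \emph{cost} $\cH(W)$ is the entropy of the law of $(\omega_{\le s-\ell},\eta^W)$ with respect to that of $(\omega_{\le s-\ell},\eta)$. It is at most $\ln2$ at level $0$.

\step{Step 4: the cost of doubling.}
Let $\kappa_W$ be the law of $(\omega_{\le s-\ell},\eta^W)$ restricted to $\cD_W$. We claim that, with respect to the law of $(\omega_{\le s-\ell},\eta)$,
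\begin{equation}\label{eq:double}
\Ent^+(\kappa_W)\le\varepsilon\big(4\ln M+3+\cN(W)\big).
\end{equation}
By convexity it suffices to treat one pair $I=(t,t+l]$, $I'=(t+2l,t+3l]$, without the factor $\varepsilon$. Put $a=t-l$, $b=t+3l$, $t'=t+4l$, $\cC=\cC_I\cap\cC_{I'}$ and $\eta'=\eta^{A_I\cup A_{I'}}$. Replacing $\omega_{\le s-\ell}$ by $\omega_{\le a}$ can only increase $\Ent^+$.

Let $F$ be the density of $(\omega_{\le a},\eta)$ with respect to $\QQ_I$, and let $F'$ be that of $(\omega_{\le a},\eta')$ restricted to $\cC$. Write $F=F_1F_2$, where $F_1$ is the marginal density up to time $t'$ and $F_2$ is the conditional density of $\eta_{>t'}$. Write $F'=F_1'F_2'$ in the same way. Omitting the argument $\omega_{\le a}$, we have
\[
\ln\frac{F'(\eta')}{F(\eta')}=\ln F_1'(\eta')+\ln\frac1{F_1(\eta)}+\ln\frac{F_2'(\eta')}{F_2(\eta)}+\ln\frac{\mu^\eta(\omega_{\le a})}{\mu^{\eta'}(\omega_{\le a})}.
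\]
We take expectations on $\cC$. Applying \eqref{eq:cheap} to $I'$ and then to $I$ gives $F_1'\le M^4$. The second term contributes at most $\EE[1/F_1]\le1$. The fourth contributes at most $1$, by \eqref{eq:max}.

For the third, let $F_3$ be the conditional density of $\eta_{>t'}$ given $\cF_{b,t'}$. This $\sigma$-field and the auxiliary variables determine $\cC$ and $\eta'_{\le t'}$, and $\eta'_{>t'}=\eta_{>t'}$. Given them, $\ln(F_2'/F_3)$ has nonpositive mean and $\ln(F_3/F_2)$ has nonnegative mean. So the third term contributes at most
\[
\EE[\ln(F_3/F_2)]=\Inf(\omega_{(a,b]};\eta_{>t'}|\cF_{a,t'})\le\cN(W),
\]
by \eqref{eq:chain}. This proves \eqref{eq:double}.

Now let $J(W)=\Inf\big(I_W;(\omega_{\le s-\ell},\eta^{I_W})\big)$. The entropy of a mixture is the mean entropy of its components minus the information on the index. So the law of $(\omega_{\le s-\ell},\eta^{I_W})$ has entropy at most $\frac1K\sum_I\cH(I)-J(W)$. The law defining $\cH(W)$ is the sum of $\kappa_W$ and of a measure smaller than this mixture. Therefore
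\[
\bar\cH_r\le\bar\cH_{r-1}-\bar J_r+2+\varepsilon(4\ln M+3+\bar\cN_r).
\]
We require $\varepsilon(4\ln M+3+C_1)\le1$. Since costs are nonnegative, we obtain
\begin{equation}\label{eq:J}
\sum_{r=1}^R\bar J_r\le4R .
\end{equation}

\step{Step 5: most blocks are cheap.}
For a child $I=(t,t+l]$ of $W$, write $\rho_I=\rho_I'\rho_I''$, where $\rho'_I$ is the marginal density up to time $t+2l$. Evaluate these at $(\omega_{\le s-\ell},\eta^I)$. By convexity of the entropy,
\[
\EE[\ln\rho_I'']\le\Inf(\omega_{\le t+l};\eta_{(t+2l,s+2\ell]}|\eta_{\le t+2l})\le\cN(W).
\]
Hence $\PP(\rho_I''>M)\le(\cN(W)+1)/\ln M$.

Say that a configuration has an \emph{alarm} at $I$ if $\rho'_I>M$. Under $\QQ_W$, some alarm occurs with probability at most $K/M$. By \eqref{eq:chain}, the law of $(\omega_{\le s-\ell},\eta_{\le s+2\ell})$ has entropy at most $\cN(W)$ with respect to $\QQ_W$. By \eqref{eq:ent}, the unmodified configuration has an alarm with probability at most $(\cN(W)+1)/\ln(M/K)$.

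Suppose that it has none, and that $(\omega_{\le s-\ell},\eta^{I_W})$ has an alarm at $I_W$. Then the first alarm of the latter is at $I_W$ or at the preceding child. If $I_W$ were independent of the configuration, this would have probability at most $2/K$. By \eqref{eq:ent}, it has probability at most $(J(W)+1)/\ln(K/2)$. Together with \eqref{eq:noise} and \eqref{eq:J}, these bounds give
\[
\frac1R\sum_{r=1}^R\overline{\PP(\cC_W^c)}_r\le\varepsilon+\frac5{\ln(K/2)}+\frac{2(C_1+1)}{\ln(M/K)}.
\]
We choose $K$, then $M$, then $\varepsilon$, so that the right side is at most $c_0/20$.

\step{Step 6: conclusion.}
Let $W_R$ be a uniform block of level $R$, let $W_{r-1}=I_{W_r}$, and write $W_0=\{t_*\}$. Put $\Delta_r=\sum_{i\le r}1_{\cD_{W_i}}$. The $\chi_{W_r}$ are i.i.d., and $\chi_{W_r}$ is independent of the cheapness of $W_{r-1}$ and its partner. Thus
\[
\EE\Big[\sum_r\chi_{W_r}-\Delta_R\Big]\le2\varepsilon(1+c_0R/20),\qquad \PP(\Delta_R<\varepsilon R/2)\le\tfrac25c_0+o(1).
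\]
The time $t_*$ is good with probability at least $c_0-o(1)$. So, if $r$ is uniform in $\{1,\dots,R\}$,
\[
\PP(\cD_{W_r},\ t_*\text{ is good},\ \Delta_r\ge\varepsilon R/4)\ge c_0\varepsilon/8 .
\]
Exchanging $I_W$ with its partner when $\cD_W$ occurs preserves $\PP$, and changes none of the sets $A$ and events $\cC,\cD$. Given $W_r$, and given all variables up to such exchanges inside $W_r$, the time $t_*$ takes each value in $A_{W_r}$ with probability $2^{-\Delta_r}$. If $A_{W_r}$ has fewer than $2^{\varepsilon R/8}$ good times, the last event therefore has conditional probability at most $2^{-\varepsilon R/8}$. By \eqref{eq:gain}, there is $c>0$ such that
\begin{equation}\label{eq:last}
\PP\big(\cD_{W_r},\ G_n(\eta^{W_r})\ge G_n(\eta)+2n^{2c}\big)\ge c_0\varepsilon/10 .
\end{equation}
Let $\kappa$ be the law of $\eta^{W_r}$ restricted to $\cD_{W_r}$. By \eqref{eq:double} and convexity, $\Ent^+(\kappa|Q)\le1$. Hence $\kappa(E)\le e^xQ(E)+1/x$ for all $x>0$. For $E=\{|G_n|\ge n^{2c}\}$, \eqref{eq:last} gives $Q(E)+\kappa(E)\ge c_0\varepsilon/10$, so $Q(E)$ is bounded below. Finally, $Q[|G_n|]\le2Q[(G_n)_-]\le2D(n)$.
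\end{proof}

\subsection{Rich cells}\label{sec:cells}
Let $\LL=\{(t,x):t+x_1+\dots+x_d\text{ is even}\}$. A box is a set
\[
B=B(a,b)=\{(t,x)\in\LL:|t|\le a,\ |x|_\infty\le b\},
\]
and $\theta B$ means $B(\theta a,\theta b)$. We write $\|\cdot\|$ for the norm of $L^k(Q)$, where $k$ is a large integer fixed below.

\begin{definition}
A \emph{cell} is a triple $(B,\tau,\sigma)$, with $a,b\ge100$ and $\tau$ even, such that
\[
\big\|\max_{z\in B}G(z,\tau)_-\big\|\le\sigma,\qquad\big\|\max_{z\in B}G(-\tau,z)_-\big\|\le\sigma .
\]
\end{definition}

In a cell, $B$ lies strictly between the times $-\tau$ and $\tau$, and $a,b\le2\tau$. Let $G^B$ be defined like $G$, using only the paths contained in $\frac34B$.

\begin{proposition}\label{prop:rich}
There are a positive function $q$ and a sequence of cells, with $\tau\to\infty$ and $\sigma/\ln\tau\to\infty$, such that
\[
Q\big(\max_{z,z'}G^B(z,z')\ge M\sigma\big)\ge q(M)\qquad\text{for all }M\ge1 .
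\]
\end{proposition}

We call these cells \emph{rich}. We first find a piece of the polymer which occurs in a given place with probability bounded below. Let $(B_0,\tau_0,\sigma_0)$ be a cell, and let $B$ be a box whose sides are between $1$ and $2^k$ times those of $B_0$. For $u\in\LL$ set
\[
V_u=\max_{z,z'\in B_0/10}G^B(z,u+z').
\]

\begin{lemma}\label{lem:piece}
There is $q_k>0$ such that, if $\sigma_0/\ln\tau_0$ is large enough in terms of $k$, one of the following holds for some $u\in B$:
\begin{itemize}
\item[(i)] $Q(V_u\ge3\sigma_0)\ge q_k$;
\item[(ii)] $u=(t,x)$ satisfies $t>a/4$ or $|x|_\infty>b/4$, and $Q(V_u\ge-20\sigma_0)\ge q_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $G^*(z,z')$ using the paths which stay in $z+\frac12B$ before their last step. Cut each path of length $n$ from the origin into pieces. A piece starting at $z$ ends at the first $z'$ such that $z'\notin z+\frac12B$, or $G^*(z,z')\ge3\sigma_0$, or the time is $n$. Let $e^{U(z,z')}$ be the total weight of the possible pieces from $z$ to $z'$. Then $U\le G^*$. Decomposing on the last step gives $U(z,z')\le3\sigma_0+\beta\eta(z')-p$.

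The sequence $0=z_0,\dots,z_m$ of cutting points has $m\ge n/a$, and there are at most $|B|^m$ sequences for a given $m$. Hence some sequence satisfies
\[
\sum_jU(z_{j-1},z_j)\ge G_n-m\ln(2|B|).
\]
With probability tending to $1$ as $n\to\infty$, we have $G_n\ge-n/a$. By a union bound, with probability tending to $1$ all sequences also satisfy $\sum_j(\beta\eta(z_j)-p)_+\le m\sigma_0$. The chosen sequence then has $\sum U\ge-m\sigma_0$ and $\sum U_+\le4m\sigma_0$. So $U<-20\sigma_0$ for at most $m/4$ of its pieces.

Call $(z,z')$ \emph{useful} if $G^*(z,z')\ge3\sigma_0$, or if $z'\notin z+\frac12B$ and $G^*(z,z')\ge-20\sigma_0$. We have found a sequence with at least $m/2$ useful pairs.

Choose $X\subset\LL$ such that $B\subset X+B_0/10$ and $|X|\le N_k$, with $N_k$ depending only on $k$ and $d$. By induction there are points $\bar z_j$, with $\bar z_0=0$ and increments in $X$, such that $z_j\in\bar z_j+B_0/10$. Let $E$ be the event that some useful pair starts in $B_0/10$. At least $m/2$ of the translates of $E$ by the $\bar z_j$ occur, and they are witnessed in disjoint time intervals. By the van den Berg--Kesten inequality \cite{BK,AGH}, this has probability at most $\sum_{m\ge n/a}(2N_k)^mQ(E)^{m/2}$. It follows that $Q(E)\ge(4N_k)^{-2}$.

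Finally we fix the type of the useful pair and a point $u\in X$ with $z'\in u+B_0/10$. This divides the probability by at most $2N_k$. The paths involved lie in $\frac34B$, and $u$ differs from $z'-z$ by an element of $B_0/5$.
\end{proof}

Ehrhard's inequality \cite{Eh} states that $\mathsf N^{-1}\circ\gamma$ is concave under Minkowski combinations of convex sets, where $\gamma$ is a Gaussian measure and $\mathsf N$ is the standard normal distribution function. Apply it to the sublevel sets of a convex function of a Gaussian vector. It shows that this function has the law of $F(\xi)$, where $\xi$ is standard Gaussian and $F$ is convex and nondecreasing.

\begin{proof}[Proof of proposition \ref{prop:rich}]
We enlarge a cell in rounds of $k$ steps. Let $(B_0,\tau_0,\sigma_0)$ be the cell at the start of the round, and $(B,\tau,\sigma)$ the current cell. Take $u=(t,x)$ from lemma \ref{lem:piece}, and write $V_u=F(\xi)$ in law as above.

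Put $\delta(v)=\|G(0,v)_-\|$. This function is subadditive, and invariant under reflections and permutations of the space coordinates. Connect $-\tau_0$ to $B_0$, and $u+B_0$ to $u+\tau_0$. Since $G$ has nonpositive mean, we get
\begin{equation}\label{eq:conn}
F(0)\le Q[V_u]\le2\sigma_0,\qquad\delta(u+2\tau_0)\le2\sigma_0+\|(V_u)_-\| .
\end{equation}
Fix $r\ge\|\xi\|$ such that $Q(\xi\ge r)<q_k$.

If $F(2r)\ge3\sigma_0$, we \emph{stop}. In that case convexity gives $F(2rM)\ge M\sigma_0$, so that
\begin{equation}\label{eq:stop}
Q(V_u\ge M\sigma_0)\ge Q(\xi\ge2rM)\qquad\text{for all }M\ge1 .
\end{equation}

Otherwise we are in case (ii), and $-20\sigma_0\le F(r)\le F(2r)<3\sigma_0$. By convexity, $F(y)\ge-20\sigma_0-23\sigma_0(r-y)_+/r$ for all $y$. Then \eqref{eq:conn} gives $\delta(u+2\tau_0)\le68\sigma_0$. The point is that this bound does not depend on $k$. Adding a reflected copy of $u+2\tau_0$, we see that $\delta\le136\sigma_0$ at the points $(2t+4\tau_0,0)$ and $(2t+4\tau_0,\pm2|x|_\infty e_j)$.

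If $t>a/4$, set
\[
B'=B(3a/2,b),\qquad\mathcal V=\{0,\pm2t\}\times\{0\},\qquad\tau'=8\tau_0+2t .
\]
If not, then $|x|_\infty>b/4$, and we set
\[
B'=B(a,3b/2),\qquad\mathcal V=\{0\}\times\{0,\pm2|x|_\infty\}^d,\qquad\tau'=d(2t+4\tau_0).
\]
In both cases $B'\subset\mathcal V+B$, and $\delta(\tau'\pm v)\le272d\sigma_0$ for $v\in\mathcal V$. Join a point of $v+B$ to $\tau+\tau'$ through $v+\tau$, and proceed symmetrically on the other side. A maximum of $3^d$ variables costs a factor $3^{d/k}$ in $L^k$. Hence
\[
\big(B',\ \tau+\tau',\ 3^{d/k}(\sigma+272d\sigma_0)\big)
\]
is a cell. This completes one step.

Throughout a round, $\sigma\le A\sigma_0$ with $A=3^d(1+272dk)$, and $\tau\le C_k\tau_0$. When the round ends or we stop, we increase $\sigma$ to $A\sigma_0$. We start from any cell with $\sigma\ge\tau$ and $\tau$ large. Then $\sigma/\ln\tau$ does not decrease from one round to the next, so that lemma \ref{lem:piece} always applies.

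Suppose that we never stop, and let $\tau_j$ be the value of $\tau$ after $j$ rounds. Each step multiplies $ab$ by $3/2$, so $\tau_j\ge(3/2)^{kj/2}$. Also $\tau_{j+1}\le C_k\tau_j$ and $D(\tau_j)=O(A^j)$. Expand an even $n$ greedily as a sum of the $\tau_j$ and a bounded remainder. Each $\tau_j$ is used at most $C_k$ times, so subadditivity gives
\[
D(n)=O(n^\gamma),\qquad\gamma=\frac{2\ln A}{k\ln(3/2)} .
\]
We fix $k$ so large that this contradicts proposition \ref{prop:poly}. The procedure thus stops, however large the initial $\tau$ is. By \eqref{eq:stop}, the proposition holds with $q(M)=Q(\xi\ge2rAM)$.
\end{proof}

\section{Proof of theorems \ref{th:bulk}, \ref{th:end}, \ref{th:start}}

\subsection{Some preliminary lemmas}
Given a rich cell, we put $L=6\tau$ and $T=T_{0,L}$. ``Large'' will mean far enough in the sequence of proposition \ref{prop:rich}. The boxes $B_1=\tau+B$ and $B_2=5\tau+B$ lie in the time intervals $S_1=(0,2\tau]$ and $S_2=(4\tau,6\tau]$. Let $Y_i=\max_{z,z'\in B_i}G(z,z')\ge0$, and
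\begin{align*}
\Gamma={}&\max_{B_1}G(0,\cdot)_-+\max_{B_1}G(\cdot,2\tau)_-+G(2\tau,4\tau)_-\\
&+\max_{B_2}G(4\tau,\cdot)_-+\max_{B_2}G(\cdot,L)_- .
\end{align*}
The variable $\Gamma$ is nonincreasing in $\eta$, and $Q[\Gamma]\le6\sigma$. By superadditivity,
\begin{equation}\label{eq:Gamma}
G(0,L)\ge Y_1+Y_2-\Gamma,\qquad G(0,z)\wedge G(z,L)\ge-\Gamma\quad(z\in B_1\cup B_2).
\end{equation}
In particular $D(L)\le6\sigma$ and $Q[Y_1+Y_2]\le6\sigma$. Harris' inequality gives
\begin{equation}\label{eq:jump}
Q(G(0,L)\ge M\sigma)\ge q'(M):=q(M+12)/2 .
\end{equation}
We measure the size of boundary conditions by
\[
\mathsf e(f,g)=\frac1\sigma Q\Big[\ln^+\frac{\langle f,Tg\rangle}{\langle f,g\rangle}\Big]\le6+\frac1\sigma Q\Big[\ln\frac{\langle f,Tg\rangle}{\langle f,g\rangle}\Big].
\]
Here the expectation is on $T$ only, and the inequality comes from \eqref{eq:insert}.

\begin{lemma}\label{lem:atom}
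For each $M$ and all large rich cells, $\mathsf e(f,g)\le M$ implies that $\max fg\ge e^{-\sigma}\langle f,g\rangle$.
\end{lemma}

\begin{proof}
Suppose that $m=fg/\langle f,g\rangle$ is everywhere less than $e^{-\sigma}$. The sum $\sum_xm(x)1\{T(x,x)\ge e^{(2M+2)\sigma}\}$ has mean at least $q'(2M+2)$. Its variance is at most $(2L+1)^de^{-\sigma}$, which tends to $0$. By \eqref{eq:insert}, $\langle f,Tg\rangle\ge e^{(2M+1)\sigma}\langle f,g\rangle$ with probability at least $1/2$. So $\mathsf e(f,g)>M$.
\end{proof}

Let $Z'$ be a partition function, or a sum of several. We denote by $Z'_{\pi,S}$ the contribution of the paths which do not meet $\pi$ at any time in $S$.

\begin{lemma}\label{lem:harris}
Let $\mu$ be a polymer measure with partition function $Z$. Let $\Xi$ be a function of $\eta$, with values in $[0,1]$, such that $\Xi/Z$ is nonincreasing. Then
\[
Q\big[\Xi\,\mu(\pi:Z'_{\pi,S}>e^s)\big]\le Q\big[\Xi\,Q(Z'>e^s|\eta_{S^c})\big].
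\]
\end{lemma}

\begin{proof}
Fix $\pi$, and condition on $\eta_{S^c}$ and on the weights along $\pi$. In the remaining weights, $\Xi\mu(\pi)$ is nonincreasing and $Z'_{\pi,S}$ is nondecreasing. Moreover $Z'_{\pi,S}$ is at most $Z'$, and does not involve the weights of $\pi$ at times in $S$. Apply Harris' inequality and sum over $\pi$.
\end{proof}

The next lemma uses a large gain in each of $B_1$ and $B_2$ to make two polymers agree between them.

\begin{lemma}\label{lem:two}
For each $M$ there is $c(M)>0$ such that the following holds for all large rich cells. Let $\mu^\pm$ be the $(f^\pm,g^\pm)$-polymers on $[0,L]$, where $\mathsf e(f^\pm,g^\pm)\le M$. Let $E$ be an event, invariant under space translations, which concerns the environment and the path at times in $(2\tau,4\tau]$. Then
\[
Q[\mu^+(E)]+Q[\mu^-(E^c)]\ge c(M).
\]
\end{lemma}

\begin{proof}
By lemma \ref{lem:atom}, we may translate and rescale each pair so that $f^\pm(0)=g^\pm(0)=1$, and so that $Z^\pm=\langle f^\pm,Tg^\pm\rangle$ satisfies $Q[\ln^+Z^\pm]\le(M+1)\sigma$. Let $\mu$ be the $(\delta_0,\delta_0)$-polymer. Its partition function $Z=T(0,0)$ is at most $Z^\pm$. Put $Z'=Z^++Z^-$.

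Let $O_i$ be the contribution to $Z'$ of the paths which avoid $B_i$. Let $\alpha_i^\pm$ be the total weight, with $f^\pm$ included, of the paths from time $0$ up to their first visit to $B_i$. Let $\hat\alpha_i^\pm$ be the total weight, with $g^\pm$ included, of the paths from their last visit to $B_i$ up to time $L$. Set $R_i=O_i+\sum_\pm\alpha_i^\pm\hat\alpha_i^\pm$. Then
\begin{equation}\label{eq:R}
Z'\le R_i\,e^{Y_i}.
\end{equation}
The variable $R_i$ does not depend on the weights in $B_i^\circ$, the corresponding translate of $\frac34B$. By \eqref{eq:Gamma}, $\alpha_i^\pm$ and $\hat\alpha_i^\pm$ are at most $e^\Gamma Z^\pm$. So there is $M_1=M_1(M)$ such that $Q(R_i>e^{M_1\sigma})\le1/100$ and $Q(\Gamma>M_1\sigma)\le1/10$.

Consider the event
\[
\cE=\big\{Q(R_1>e^{M_1\sigma}|\eta_{S_2^c})\le\tfrac1{10}\big\}\cap\big\{Q(R_2>e^{M_1\sigma}|\eta_{S_1^c})\le\tfrac1{10}\big\}.
\]
It is decreasing, has probability at least $8/10$, and does not depend on the weights in $B_1^\circ\cup B_2^\circ$. Put $M_2=2M_1+3$. By proposition \ref{prop:rich} and Harris' inequality in these weights, the event
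\[
\cE\cap\{\Gamma\le M_1\sigma\}\cap\{Y_1\wedge Y_2\ge M_2\sigma\}
\]
has probability at least $\frac7{10}q(M_2)^2$. Since $Q[Y_1\vee Y_2]\le6\sigma$, there is a deterministic $y$ such that this event and $\{y-\sigma<Y_1\vee Y_2\le y\}$ occur together with probability at least some $c_1(M)>0$. Put $s=y+M_1\sigma$. When both occur, \eqref{eq:Gamma} gives $\ln Z\ge s+2\sigma$. Therefore
\[
\Xi=1_\cE\,1_{Y_1\vee Y_2\le y}\,\min(1,Ze^{-s-2\sigma})
\]
satisfies $Q[\Xi]\ge c_1$. Also $\Xi/Z$ is nonincreasing.

The variable $Y_i$ depends only on $\eta_{S_i}$. By \eqref{eq:R}, we have $Q(Z'>e^s|\eta_{S_i^c})\le1/10$ for $i=1,2$ wherever $\Xi>0$. Apply lemma \ref{lem:harris} for $S_1$ and $S_2$, and note that $Q[\Xi;Z<e^{s+\sigma}]\le e^{-\sigma}$. We find that the pairs $(\eta,\pi)$ with
\[
Z\ge e^{s+\sigma},\qquad Z'_{\pi,S_1}\le e^s,\qquad Z'_{\pi,S_2}\le e^s
\]
have $Q\otimes\mu$-probability at least $\frac8{10}c_1-e^{-\sigma}$. For such a pair, a sample of $\mu^\pm$ meets $\pi$ in both $S_1$ and $S_2$ with probability at least $1-2e^{-\sigma}$.

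When two paths meet in both intervals, exchange their portions between the first meeting in $S_1$ and the last meeting in $S_2$. This involution preserves $\mu\otimes\mu^\pm$. Hence $\mu^+(E)$ is at least the $\mu\otimes\mu^+$-probability that $\pi\in E$ and both meetings occur. The same holds for $\mu^-$ and $E^c$. Adding the two bounds gives the lemma, with $c=c_1/2$.
\end{proof}

A single meeting can be forced with conditional probability close to one.

\begin{lemma}\label{lem:one}
For each $M$ and $\delta>0$ there is $q_*>0$ such that the following holds for each $C$ and all rich cells which are large enough in terms of $M,\delta,C$. Let $\mu$ be a polymer with partition function $Z$. Let $Z^*$ be a random variable, stochastically larger than $T(0,0)$, with $Q[|\ln Z-\ln Z^*|]\le C$. Then there is a function $\Xi\in[0,1]$ of $Z^*$, with $Q[\Xi]\ge q_*$, such that
\[
Q\big[\Xi\ \mu\otimes\mu'(\text{no meeting at a positive time})\big]\le\delta\,Q[\Xi]
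\]
for every polymer $\mu'$ on the same time interval whose partition function satisfies $Z'\ge Z$ and $Q[\ln^+Z']\le M\sigma$.
\end{lemma}

\begin{proof}
Put $s=4M\sigma/\delta$ and $q_*=q'(4M/\delta+2)$. Choose $K$ with $e^{-K}\le\delta q_*/4$, and let
\[
\chi(z)=\min\big(1,(ze^{-s-2\sigma})^{K/\sigma}\big),\qquad\Xi=\chi(Z^*).
\]
By \eqref{eq:jump}, $Q[\Xi]\ge q_*$. For $\sigma\ge K$, the function $\chi(z)/z$ is nonincreasing. Apply lemma \ref{lem:harris} to $\chi(Z)$, with $S$ the set of all positive times. Since $Q(Z'>e^s)\le\delta/4$, we get, by distinguishing whether $Z\ge e^{s+\sigma}$,
\[
Q[\chi(Z)\,\mu\otimes\mu'(\text{no meeting})]\le\tfrac\delta4Q[\chi(Z)]+e^{-K}+e^{-\sigma}.
\]
Finally, $Q[|\chi(Z)-\Xi|]\le KC/\sigma$, which tends to $0$.
\end{proof}

The last lemma lets us repeat this attempt on many scales.

\begin{lemma}\label{lem:trials}
Let $(\cH_j)_{0\le j\le J}$ be a filtration, and $X$ a random variable with $|X|\le1$. Let $A_j\in\cH_{j-1}$, and let $\Xi_j\in[0,1]$ be $\cH_j$-measurable. Suppose that, on $A_j$,
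\[
\EE[\Xi_j|\cH_{j-1}]\ge q_*,\qquad|\EE[\Xi_jX|\cH_{j-1}]|\le2\delta\,\EE[\Xi_j|\cH_{j-1}].
\]
If $J\ge1/(\delta q_*)$, then $|\EE[X]|\le3\delta+\frac1J\sum_j\PP(A_j^c)$.
\end{lemma}

\begin{proof}
Let $\Pi_j=\prod_{i\le j}(1-1_{A_i}\Xi_i)$, so that $1=\Pi_J+\sum_j\Pi_{j-1}1_{A_j}\Xi_j$. Multiplying by $X$ gives $|\EE[X]|\le\EE[\Pi_J]+2\delta$. Taking expectations in the identity gives $1\ge q_*\sum_j(\EE[\Pi_J]-\PP(A_j^c))$.
\end{proof}

\subsection{Proof of theorem \ref{th:bulk} and corollary \ref{cor:C1}}
We may assume that $|\phi|\le1$. For $|h|\le1$, let $\mu^h_n$ be the measure proportional to $w(\pi)e^{h\Phi_{(0,n]}}$, and let $e^{G_n(h)}$ be its partition function. The sequence $Q[G_n(h)]$ is superadditive up to the constant $2r$. So $\Lambda(h)=\lim n^{-1}Q[G_n(h)]$ exists. It is convex, and $\Lambda(0)=0$.

Changing $\eta_t$ into $\eta'_t$ changes $G_n(h)$ by at most $C+\beta\max_{|x|\le n}|\eta(t,x)-\eta'(t,x)|$. The martingale increments $\Delta_t$ of $G_n(h)$ therefore satisfy $Q[\Delta_t^2e^{|\Delta_t|/\sqrt n}\,|\,\eta_{<t}]\le C\ln^2n$ for large $n$. Consequently
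\begin{equation}\label{eq:conc}
Q\big[\exp\big(\pm n^{-1/2}(G_n(h)-Q[G_n(h)])\big)\big]\le e^{C\ln^2n}.
\end{equation}
In particular $G_n(h)/n\to\Lambda(h)$ almost surely. By Chernoff's bound, the theorem follows if $\Lambda$ is differentiable at $0$.

Suppose that it is not. After an affine change of $\phi$, we have $\Lambda'(0-)<0<v:=\Lambda'(0+)$. Let $n=N\ell$ and $\Phi_j=\Phi_{(j\ell,(j+1)\ell]}$. We claim that
\begin{equation}\label{eq:pure}
\lim_{\ell\to\infty}\limsup_{h\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{j<N}Q[\mu_n^h(\Phi_j\le0)]=0 .
\end{equation}

Put $\Psi=\sum_j(\Phi_j-v\ell)_+$ and $\theta=\ell^{-1/2}$, and fix $h_0\in(0,1)$. Decompose on the positions at the times $j\ell$, and use the subadditivity of $x^\theta$ and $e^{x_+}\le1+e^x$. This gives
\[
Q\Big[\Big(\sum_\pi w(\pi)e^{h_0\Psi}\Big)^\theta\Big]\le\Big((2\ell+1)^d\,Q\big[e^{\theta G_\ell(0)}+e^{\theta(G_\ell(h_0)-h_0v\ell)}\big]\Big)^N.
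\]
By \eqref{eq:conc} and $\Lambda(h_0)\ge h_0v$, the logarithm of $\sum_\pi we^{h_0\Psi}$ has mean at most $n(\Lambda(h_0)-h_0v+o_\ell(1))$. By Jensen's inequality,
\[
h_0\,\mu_n^h[\Psi]\le\ln\sum_\pi w(\pi)e^{h_0\Psi}-G_n+2hn .
\]
Letting $h_0\to0$ last, we see that $n^{-1}Q[\mu^h_n[\Psi]]$ vanishes in the limit of \eqref{eq:pure}. On the other hand, convexity in $h$ gives $Q[\mu_n^h[\Phi_{(0,n]}]]\ge vn-o(n)$ for $h>0$. Also $\Phi_{(0,n]}$ and $\sum_j\Phi_j$ differ by at most $2rN$. So the mean of $n^{-1}\sum_j(\Phi_j-v\ell)_-$ vanishes in the same limit, and \eqref{eq:pure} follows.

Now fix $\epsilon>0$ and a large rich cell, and take $\ell=2\tau$, so that $L=3\ell$. Let $h>0$ be small, with $h(L+2r)\le1$. There are arbitrarily large $n=N\ell$ such that $Q[G_n(h)-G_{n-L}(h)]\le L\Lambda(h)+1\le2$. By \eqref{eq:pure}, we can choose such an $n$ and some $1\le j\le N-2$ with $Q[\mu^h_n(\Phi_j\le0)]\le\epsilon$.

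Put $s=(j-1)\ell$. Let $f(x)$ be the sum of $we^{h\Phi_{(0,s]}}$ over the paths from $0$ to $(s,x)$. Let $g(x)$ be the sum of $we^{h\Phi_{(s+L,n]}}$ over the paths from $(s+L,x)$ to time $n$. These functions are independent of $T_{s,s+L}$. The omitted terms change the weight of a path by a factor between $1/e$ and $e$. Hence:
\begin{itemize}
\item the $(f,g)$-polymer on $[s,s+L]$ is at most $e^2$ times the marginal of $\mu^h_n$;
\item $\ln\langle f,T_{s,s+L}g\rangle$ is within $1$ of $G_n(h)$;
\item $\ln\langle f,g\rangle$ is within $1$ of a copy of $G_{n-L}(h)$.
\end{itemize}
It follows that $Q[\mathsf e(f,g)]\le6+4/\sigma\le7$. So some realization $(f^+,g^+)$ satisfies
\[
\mathsf e(f^+,g^+)\le14,\qquad Q[\mu^+(\Phi_{(2\tau,4\tau]}\le0)]\le2e^2\epsilon .
\]
The same argument for $-\phi$ gives $(f^-,g^-)$ with $\mathsf e(f^-,g^-)\le14$ and $Q[\mu^-(\Phi_{(2\tau,4\tau]}\ge0)]\le2e^2\epsilon$. If $4e^2\epsilon<c(14)$, this contradicts lemma \ref{lem:two}. The theorem is proved.

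For the corollary, suppose first that $p(\beta)<\lambda(\beta)$. Take $\phi_t=(\eta(t,\omega_t)\wedge K)\vee(-K)$. By \eqref{eq:animal}, $|p(\beta+h)-p(\beta)-\Lambda(h)|\le|h|\epsilon_K$ with $\epsilon_K\to0$. So the jump of $p'$ at $\beta$ is at most $2\epsilon_K$ for every $K$, and it vanishes. If $p(\beta)=\lambda(\beta)$, the convex function $p$ touches the smooth function $\lambda$ from below, so it is again differentiable at $\beta$. A differentiable convex function is $C^1$. \qed

\subsection{Proof of theorems \ref{th:end} and \ref{th:start}}
Fix $\delta\in(0,1)$ and put $M=7/\delta$. Let $q_*$ be given by lemma \ref{lem:one} for $M+2$ and $\delta$, and let $J\ge1/(\delta q_*)$. We choose rich cells numbered $J,J-1,\dots,1$, in this order, with lengths $L_j$. Put $\ell_j=L_{j+1}+\dots+L_J$. Cell $j$ is taken large in terms of $M$, $\delta$ and $\ell_j$.

\medskip
\noindent\emph{Proof of theorem \ref{th:end}.}
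For a finitely supported probability $f$, let $f[n]$ be the endpoint distribution of the $(f,1)$-polymer on $[0,n]$. This is a Markov chain on $\cP$, and $f_n=\delta_0[n]$. Let $\mathcal W$ be the Wasserstein distance between laws on $\cP$. Set
\[
b(f)=\frac1J\sum_{j=1}^JQ\big(\mathsf e_j(f[\ell_0-\ell_{j-1}],1)>M\big).
\]
We claim that
\begin{equation}\label{eq:forget}
\mathcal W\big(\text{law of }f[\ell_0],\ \text{law of }f'[\ell_0]\big)\le3\delta+b(f)+b(f').
\end{equation}

Consider first one cell. Apply lemma \ref{lem:one} to the $(\delta_0,1)$-polymer on $[0,L_j+\ell_j]$, with $Z^*=e^{G_{L_j}}$. Adding $\ell_j$ steps with a free end changes the logarithm of any partition function by at most $C(\ell_j)$ in $L^1$, by Jensen's inequality. So the lemma applies, and it gives a function $\Xi$ of the first $L_j$ slices.

Suppose that $\mathsf e_j(f,1)\le M$ and that $f$ is maximal at $0$. By lemma \ref{lem:atom}, the $(f/f(0),1)$-polymer on the same interval satisfies $Q[\ln^+Z']\le(M+2)\sigma_j$, and clearly $Z'\ge Z$. Exchanging two paths after their first meeting shows that the distance between the endpoint laws is at most the probability of no meeting. Hence
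\begin{equation}\label{eq:stage}
Q\big[\Xi\,\|f[L_j+\ell_j]-\delta_0[L_j+\ell_j]\|_{TV}\big]\le\delta\,Q[\Xi].
\end{equation}

Now run the chains from $f$ and $f'$ in $J$ stages, of durations $L_1,\dots,L_J$. At the start of a stage, translate each distribution so that it is maximal at $0$, and then use the same environment for both. Let $\cH_j$ be generated by the first $j$ stages. Let $A_j$ be the event that both distributions satisfy $\mathsf e_j(\cdot,1)\le M$ at the start of stage $j$, and let $\Xi_j$ be the function $\Xi$ of that stage. Take $X=\varphi(f[\ell_0])-\varphi(f'[\ell_0])$, with $\varphi$ a $1$-Lipschitz function on $\cP$.

Each chain is Markov on $\cP$ for this filtration. So $\EE[X|\cH_j]$ does not depend on how the chains are coupled after stage $j$. The hypothesis of lemma \ref{lem:trials} therefore follows from \eqref{eq:stage}, and \eqref{eq:forget} is proved.

For each cell we have $\mathsf e(f_n,1)\le6+\sigma^{-1}Q[G_{n+L}-G_n|\eta_{\le n}]$. The increments $G_{n+L}-G_n$ are bounded in $L^2$, and $G_n/n\to0$. Apply the law of large numbers for martingales along each residue class modulo $L$. It shows that the upper density of $\{n:\mathsf e(f_n,1)>M\}$ is almost surely at most $6/M$. A second application gives
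\begin{equation}\label{eq:b}
\limsup_{N\to\infty}\frac1N\sum_{n\le N}b(f_n)\le\delta\qquad Q\text{-a.s.}
\end{equation}
In particular some $f^*$ has $b(f^*)\le2\delta$. Let $\nu^\delta$ be the law of $f^*[\ell_0]$. By \eqref{eq:forget}, the conditional law of $f_{n+\ell_0}$ given $\eta_{\le n}$ is within $5\delta+b(f_n)$ of $\nu^\delta$. Hence
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\mathcal W(\text{law of }f_n,\nu^\delta)\le6\delta .
\]
The family $\nu^\delta$ is thus Cauchy as $\delta\to0$. Let $\nu_\beta$ be its limit. Then $\mathcal W(\text{law of }f_n,\nu_\beta)$ tends to $0$ in Ces\`aro mean, and so along a set of density one.

Finally, let $\varphi$ be $1$-Lipschitz. By \eqref{eq:b} and the law of large numbers for martingales, all limit points of $\frac1N\sum_{n\le N}\varphi(f_n)$ are almost surely within $6\delta$ of $\nu^\delta(\varphi)$. Let $\delta\to0$, and use a countable convergence determining family of such functions. \qed

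\medskip
\noindent\emph{Proof of theorem \ref{th:start}.}
We use the same scales, but reveal the environment backwards: let $\cH_j=\sigma(\eta_{>\ell_j})$. Apply lemma \ref{lem:one} to the $(\delta_0,\delta_0)$-polymer on $[0,\ell_{j-1}]$. We take $Z^*=\sum_xT_{\ell_j,\ell_{j-1}}(x,0)$, where $x$ runs over the points reachable from the origin in $\ell_j$ steps. Then $|\ln Z-\ln Z^*|\le\max_x|G(0,(\ell_j,x))|$, so the lemma applies. It gives a function $\Xi_j$ of $\eta_{(\ell_j,\ell_{j-1}]}$.

For $n>\ell_0$, the restriction of $\mu_n$ to $[0,\ell_{j-1}]$ is the $(\delta_0,g/g(0))$-polymer, where $g=T_{\ell_{j-1},n}1$ is $\cH_{j-1}$-measurable. Its partition function $Z'_{n,j}$ is at least $Z$. Therefore
\[
Q[\ln^+Z'_{n,j}]\le D(\ell_{j-1})+Q[G_n-G_{n-\ell_{j-1}}].
\]
We have $D(\ell_{j-1})\le6\sigma_j+D(\ell_j)\le7\sigma_j$, and the last term tends to $0$ in Ces\`aro mean. So the numbers
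\[
b_n=\frac1J\sum_{j=1}^JQ\big(Q[\ln^+Z'_{n,j}|\cH_{j-1}]>M\sigma_j\big)
\]
have upper Ces\`aro mean at most $\delta$.

Let $P_n=\mu_n(\omega_1\in\cdot)$ and $X=\|P_n-P_{n'}\|_{TV}$. Exchanging paths before their first meeting at a positive time, we bound $X$ by the sum of the probabilities that each of the two polymers fails to meet the $(\delta_0,\delta_0)$-polymer. Lemmas \ref{lem:one} and \ref{lem:trials} then give
\[
Q[\|P_n-P_{n'}\|_{TV}]\le3\delta+b_n+b_{n'} .
\]
Choose $n'=n'(\delta)$ with $b_{n'}\le2\delta$. As in the previous proof, the $P_{n'(\delta)}$ form a Cauchy family in $L^1(Q)$. Their limit $P_\infty$ satisfies $\frac1N\sum_{n\le N}Q[\|P_n-P_\infty\|_{TV}]\to0$.

Under $\mu_n$ the path is a Markov chain, whose step from $(t,x)$ has the law $P_{n-t}$ computed in the environment shifted by $(t,x)$. Define $\mu_\infty$ in the same way from $P_\infty$. The first $k$ steps involve finitely many transition probabilities, and the theorem follows. \qed

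\begin{thebibliography}{99}\small
\bibitem{Al} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997).
\bibitem{AGH} R. Arratia, S. Garibaldi, A. W. Hales, The van den Berg--Kesten--Reimer operator and inequality for infinite spaces, \emph{Bernoulli} 24 (2018).
\bibitem{BL} Y. Bakhtin, L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{BSS} R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, preprint (2023).
\bibitem{BC} E. Bates, S. Chatterjee, The endpoint distribution of directed polymers, \emph{Ann. Probab.} 48 (2020).
\bibitem{BC2} E. Bates, S. Chatterjee, Localization in Gaussian disordered systems at low temperature, \emph{Ann. Probab.} 48 (2020).
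\bibitem{BK} J. van den Berg, H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985).
\bibitem{Bo} E. Bolthausen, A note on the diffusion of directed polymers in a random environment, \emph{Comm. Math. Phys.} 123 (1989).
\bibitem{CH} P. Carmona, Y. Hu, On the partition function of a directed polymer in a Gaussian random environment, \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{Co} F. Comets, \emph{Directed Polymers in Random Environments}, Lecture Notes in Math. 2175, Springer, 2017.
\bibitem{CN} F. Comets, V.-L. Nguyen, Localization in log-gamma polymers with boundaries, \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem{CSY} F. Comets, T. Shiga, N. Yoshida, Directed polymers in a random environment: path localization and strong disorder, \emph{Bernoulli} 9 (2003).
\bibitem{CV} F. Comets, V. Vargas, Majorizing multiplicative cascades for directed polymers in random media, \emph{ALEA} 2 (2006).
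\bibitem{CY} F. Comets, N. Yoshida, Directed polymers in random environment are diffusive at weak disorder, \emph{Ann. Probab.} 34 (2006).
\bibitem{DZ} S. Das, W. Zhu, Localization of the continuum directed random polymer, arXiv:2203.03607.
\bibitem{Eh} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).
\bibitem{HH} D. A. Huse, C. L. Henley, Pinning and roughening of domain walls in Ising systems due to random impurities, \emph{Phys. Rev. Lett.} 54 (1985).
\bibitem{IS} J. Z. Imbrie, T. Spencer, Diffusion of directed polymers in a random environment, \emph{J. Stat. Phys.} 52 (1988).
\bibitem{JR} C. Janjigian, F. Rassoul-Agha, Busemann functions and Gibbs measures in directed polymer models on $\Z^2$, \emph{Ann. Probab.} 48 (2020).
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.
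\bibitem{JL} S. Junk, H. Lacoin, Strong disorder and very strong disorder are equivalent for directed polymers, arXiv:2402.02562; Coincidence of critical points for directed polymers for general environments and random walks, arXiv:2502.04113.
\bibitem{Ke} H. Kesten, Aspects of first passage percolation, Lecture Notes in Math. 1180, Springer, 1986.
\bibitem{Ke2} H. Kesten, The incipient infinite cluster in two-dimensional percolation, \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem{La} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{Ma} J. B. Martin, Linear growth for greedy lattice animals, \emph{Stochastic Process. Appl.} 98 (2002).
\bibitem{OA} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026), github.com/openai/math.
\bibitem{PV} G. Paouris, P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).
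\bibitem{Va} V. Vargas, Strong localization and macroscopic atoms for directed polymers, \emph{Probab. Theory Related Fields} 138 (2007).
\end{thebibliography}

\end{document}
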